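\documentclass[12pt,a4paper]{amsart}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
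\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}

\title[Positivity of curvature forms in high degree]{The positivity questions of Griffiths, Dinh--Nguy\^en and Hopf in high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Recent counterexamples show that Griffiths positivity implies neither the positivity of Chern forms nor the Hodge--Riemann property of the determinant.
We prove that both implications hold in high degree.
Let $\kappa$ be the ratio of the operator norm of the curvature to the least Griffiths curvature.
Then all Schur forms of degree $k\ge C\kappa^{28}$ are strictly weakly positive, whatever the rank and the dimension.
For fixed $\kappa$ and $n-k$, the determinant of a Griffiths positive $k\times k$ matrix of $(1,1)$-forms on $\C^n$ lies in the Hodge--Riemann cone once $k$ is large.
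The method also applies to the Gauss--Bonnet integrand.
It proves Hopf's sign conjecture, for both signs of curvature, on closed $n$-manifolds whose curvature operator is bounded by $cn^{1/28}$ times the least absolute value of the sectional curvature.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be a Hermitian holomorphic vector bundle of rank $r$ on a complex manifold of dimension $n$.
In a unitary frame, its curvature at a point is a Hermitian matrix $M=(\alpha_{ab})_{a,b=1}^r$ of $(1,1)$-forms on $\C^n$,
\[
 \alpha_{ab}=\frac{\ii}{2}\sum_{\mu,\nu}A_{a\bar b\mu\bar\nu}\,dz_\mu\wedge d\bar z_\nu .
\]
We regard $A$ as a Hermitian form on $\C^r\otimes\C^n$ and write $A^{\mathsf T}$ for the form attached to the transpose $M^{\mathsf T}$.
The matrix $M$ is \emph{Nakano positive} if $A>0$, \emph{dual Nakano positive} if $A^{\mathsf T}>0$, and \emph{Griffiths positive} if $A$ is positive on nonzero decomposable tensors.

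The Chern forms are given by $\det(I+tM)=\sum_jc_jt^j$.
A partition $\lambda$ of $k\le n$ with parts at most $r$ defines the \emph{Schur form} $P_\lambda(M)=\det(c_{\lambda_i-i+j})$ of degree $k$.
A real $(k,k)$-form is \emph{strictly weakly positive} if it is a positive volume form on every complex $k$-plane.
Schur classes of ample bundles are numerically positive \cite{FL}.
The corresponding pointwise question goes back to Griffiths \cite[p.~247]{Griffiths}.

\begin{problem}[Griffiths]\label{prob:G}
Are the Schur forms of a Griffiths positive matrix strictly weakly positive?
\end{problem}

Dinh and Nguy\^en introduced a cone of $(k,k)$-forms that can replace a power of the K\"ahler form in the hard Lefschetz and Hodge--Riemann theorems.
Its definition is recalled in Section~\ref{sec:forms}.
They posed the following problem \cite[Problem~2.3]{DN}.

\begin{problem}[Dinh--Nguy\^en]\label{prob:DN}
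Does the determinant of a Griffiths positive matrix lie in the Hodge--Riemann cone?
\end{problem}

Problem~\ref{prob:G} has an affirmative answer for $c_2$ \cite{Griffiths} and $c_3$ \cite{Wan}, and for all Schur forms under Nakano or dual Nakano positivity \cite{Finski}.
Problem~\ref{prob:DN} has an affirmative answer for diagonal matrices \cite{Timorin}.
In general both answers are negative.
Du found negative top Chern forms in every rank $r\ge9$ \cite{Du}.
Chen found Nakano positive $k\times k$ matrices whose determinants have singular Lefschetz maps, for all $2\le k\le n-2$ \cite{Chen}.

We show that such counterexamples must degenerate as the degree grows.
Fix the standard metrics on $\C^r$ and $\C^n$, and let $\omega$ be the standard K\"ahler form.

\begin{definition}
Let $\|M\|$ be the larger of the operator norms of $A$ and $A^{\mathsf T}$.
We call $M$ \emph{$\delta$-pinched}, where $0<\delta\le1$, if $A$ takes values in $[\delta,1]$ on decomposable unit tensors.
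The \emph{condition number} $\kappa(M)$ of a Griffiths positive matrix is $\|M\|$ divided by the minimum of $A$ on such tensors.
\end{definition}

Throughout, $C$ and $c$ denote large and small positive absolute constants, unless a dependence is indicated.

\begin{maintheorem}\label{thm:A}
If $M$ is $\delta$-pinched and $\|M\|\le c\,\delta^7k^{1/4}$, then every Schur form of $M$ of degree $k$ is strictly weakly positive.
In particular, for any Griffiths positive $M$, this holds in every degree $k\ge C\kappa(M)^{28}$.
\end{maintheorem}

The bound does not involve the rank, the dimension or the partition.
It does not force $M$ to be close to $\omega I$ or to a Nakano positive matrix.
Indeed, take any Griffiths positive $M_0$ on $\C^m$, for instance Du's example.
Sum its pullbacks under the projections $(\C^m)^j\to\C^m$, and let $M$ be the direct sum of $j$ copies of the result.
Then $\kappa(M)=\kappa(M_0)$, and a block of $M$ restricts to $M_0$.
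Yet $\det M$ is strictly weakly positive for large $j$.

\begin{maintheorem}\label{thm:B}
For every $\kappa\ge1$ and $d\ge0$ there is $k_0$ with the following property.
If $k\ge k_0$ and $M$ is a Griffiths positive $k\times k$ matrix on $\C^{k+d}$ with $\kappa(M)\le\kappa$, then $\det M$ is Hodge--Riemann with respect to $\omega$ in every bidegree $p+q=d$.
\end{maintheorem}

Some bound on $\kappa$ is necessary: the matrices in Chen's first family of counterexamples have $\kappa=O(k)$.

Problem~\ref{prob:G} has an older Riemannian counterpart.
Hopf's sign conjecture predicts that a closed manifold of even dimension $n$ has $\chi>0$ if its sectional curvature $K$ is positive, and $(-1)^{n/2}\chi>0$ if $K$ is negative.
The Gauss--Bonnet integrand $\Pf(R)$ of the curvature tensor $R$ has the predicted sign for $n\le4$ \cite{Chern}, but not always for $n=6$ \cite{Geroch}.
It has this sign if the curvature operator $\mathcal R$ is definite, hence under pinching $1-O(1/n)$ \cite{BK}.
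The $L^2$ methods of \cite{DX,JX} also require pinching that tends to $1$ as $n$ grows.
In positive curvature, counterexamples to the conjecture have been announced in dimensions $6$ and $14$ \cite{GFL,Wulle}.

We normalize $\mathcal R$ to be the identity on the unit sphere, and put $s(R)=\max_{|v|=1}|R(v,\cdot,\cdot,\cdot)|$.

\begin{maintheorem}\label{thm:C}
For every $0<\delta\le1$ there is $c_\delta>0$ with the following property.
Let $n$ be even and let $R$ be an algebraic curvature tensor on $\R^n$ with $\delta\le K\le1$ and $s(R)\le c_\delta n^{3/4}$.
Then $\Pf(R)>0$ in each of the following cases:
\begin{enumerate}
\item $\|\mathcal R\|\le c_\delta n$;
\item $\delta>1/4$.
\end{enumerate}
In the first case one can take $c_\delta=c\,\delta^7$.
\end{maintheorem}

For comparison, the sphere has $s(R)=\sqrt{2(n-1)}$, while $|K|\le1$ alone gives $s(R)\le Cn$ and $\|\mathcal R\|\le Cn$.

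\begin{corollary}\label{cor:Hopf}
Hopf's sign conjecture holds for every closed manifold of even dimension $n$, with $K>0$ or $K<0$, such that $\|\mathcal R\|\le c\,n^{1/28}\min|K|$ at each point.
\end{corollary}

\begin{proof}
At each point, multiply $R$ by a constant so that $K>0$ and $\|\mathcal R\|=1$.
Then $K\le1$ and $s(R)\le2\sqrt n$, so the first case of Theorem~\ref{thm:C} applies.
Now use the Chern--Gauss--Bonnet formula.
\end{proof}

Thus, for any fixed $\Lambda$, the conditions $K\le-1$ and $\|\mathcal R\|\le\Lambda$ give $(-1)^{n/2}\chi>0$ in all large even dimensions.

The three theorems rest on a nonvanishing result for quartic integrals over an exterior algebra, Proposition~\ref{prop:nonzero}.
Its main hypothesis is that a certain operator norm is less than $1$, by any fixed margin.
After a linear change of coordinates, positivity of the curvature gives exactly this inequality, as the spectral gap of a doubly stochastic map.
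This agreement of thresholds is the reason that $\delta$ can be arbitrary.

The change of coordinates is operator scaling \cite{Gurvits}, which was applied to Problem~\ref{prob:G} in \cite{Finski,Wan}.
The closest asymptotic results known to us are McCullagh's approximation of permanents \cite{McCullagh} and Barvinok's estimate for well-conditioned mixed discriminants \cite{Barvinok}.
In those settings the sign is known in advance.
We also use the Hubbard--Stratonovich transformation, the Schwinger--Dyson equations, and the anticommutator argument of Bell \cite{Bell} and Christiansen \cite{Christiansen}.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:quartic} treats quartic integrals.
Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C} prove Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.
Section~\ref{sec:open} states two questions that we do not settle.

\section{Preliminaries}\label{sec:prelim}

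\subsection{Hodge--Riemann forms and Schur forms}\label{sec:forms}

\begin{definition}[{\cite[Definition~2.1]{DN}}]\label{def:HR}
Let $p+q=n-k$.
A real $(k,k)$-form $\Omega$ on $\C^n$ is \emph{Lefschetz for $(p,q)$} if $\alpha\mapsto\alpha\wedge\Omega$ is injective on $(p,q)$-forms.
It is \emph{Hodge--Riemann for $(p,q)$} if it can be joined to $\omega^k$ by a path of real forms $\Omega_t$ such that $\Omega_t\wedge\omega^{2j}$ is Lefschetz for $(p-j,q-j)$, for all $t$ and all $0\le j\le\min(p,q)$.
\end{definition}

\begin{lemma}\label{lem:schur}
Write $B_{[j]}$ for the leading $j\times j$ block of a matrix $B$.
There is a constant $e_\lambda>0$ such that
\[
 P_\lambda(M)=e_\lambda\int_{U(r)}\det\Bigl(\bigoplus_i(U^*MU)_{[\lambda_i]}\Bigr)\,dU .
\]
\end{lemma}

\begin{proof}
On complex matrices, $P_\lambda$ is the character of an irreducible representation of $GL_r$.
The matrix coefficient of a unit highest weight vector is $\prod_i\det B_{[\lambda_i]}$.
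Schur orthogonality gives the formula, with $e_\lambda$ the dimension of the representation.
Being a polynomial identity, it holds for matrices of commuting forms.
\end{proof}

Being $\delta$-pinched and satisfying $\|M\|\le\Lambda$ are both preserved by unitary conjugation, principal submatrices, direct sums, convex combinations, and restriction to subspaces of $\C^n$.

\subsection{Norms of tensors}

We write $|w|$ for the Euclidean norm of a matrix or tensor, and $\|X\|$ for the operator norm of a matrix.
Splitting the indices of $w=(w_{ijkl})$ into two nonempty groups turns $w$ into a matrix.
Its operator norm is denoted by $\|w\|_{12|34}$, $\|w\|_{13|24}$, and so on.
Let $\|w\|_{2|2}$ be the maximum over the three splittings into pairs, and $\|w\|_{1|3}$ the maximum over the other four.

Products and adjoints of tensors refer to the splitting $12|34$.
Each matrix attached to $u=ww'$ is a composition of matrices attached to $w$ and $w'$, tensored with identities.
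Hence
\begin{equation}\label{eq:contract}
\begin{gathered}
 \|u\|_{12|34}\le\|w\|_{12|34}\|w'\|_{12|34},\qquad
 \|u\|_{13|24},\ \|u\|_{14|23}\le\|w\|_{1|3}\|w'\|_{1|3},\\
 \|u\|_{1|3}\le\max\bigl(\|w\|_{1|3}\|w'\|_{12|34},\ \|w\|_{12|34}\|w'\|_{1|3}\bigr).
\end{gathered}
\end{equation}
We also use the operator Cauchy--Schwarz inequality
\begin{equation}\label{eq:CS}
 \Bigl\|\sum_aX_aY_a\Bigr\|^2\le\Bigl\|\sum_aX_aX_a^*\Bigr\|\,\Bigl\|\sum_aY_a^*Y_a\Bigr\|,
\end{equation}
which holds equally with $X_a\otimes Y_a$ on the left.

\subsection{Gaussian integrals on an exterior algebra}

We recall some standard formalism \cite{Berezin}.
Let $\mathcal F=\bigoplus_m\mathcal F_m$ be the complex exterior algebra on $\eta_1,\ldots,\eta_{2N}$.
Give it the inner product $(\cdot,\cdot)$, antilinear in the first variable, for which the monomials are orthonormal.
Let $a_i^*$ be left multiplication by $\eta_i$, and $a_i$ its adjoint.
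The operator $\NN=\sum_ia_i^*a_i$ equals $m$ on $\mathcal F_m$.

For a skew-symmetric complex matrix $X$, put $Q_X=\frac12\sum X_{ij}\eta_i\eta_j$.
Let $J$ be the real orthogonal matrix with $Q_J=\sum_i\eta_{2i-1}\eta_{2i}$.
Let $\int F$ be the coefficient of $\eta_1\cdots\eta_{2N}$ in $F$, and put $\av F=\int Fe^{Q_J}$.

The operators
\[
 \phi_i=a_i^*+b_i,\qquad b_i=\sum_jJ_{ij}a_j,
\]
anticommute with each other.
We may therefore put $\widehat F=F(\phi)1$.
The inverse of $F\mapsto\widehat F$ is \emph{Wick ordering} $F\mapsto\wick F$.
The operator $\wick F(\phi)$ is obtained by expanding $F(a^*+b)$ and moving every $b$ to the right as if it anticommuted with every $a^*$.
For example, $\wick{Q_X}=Q_X-\av{Q_X}$ and $\av{Q_X}=-\frac12\tr XJ$.

By Wick's theorem, $\av F$ is the constant term of $\widehat F$, and $\av{FH}$ is the complete contraction of $\widehat F$ with $\widehat H$ by means of $J$.
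Equivalently,
\begin{equation}\label{eq:pairing}
 \av{FH}=(\widehat F^\sharp,\widehat H),
\end{equation}
where $\sharp$ is the antilinear isometry that reverses products and sends $\eta_i$ to $\sum_jJ_{ij}\eta_j$.

\begin{lemma}\label{lem:gauss}
If $F=\exp(\wick{Q_X})$ and $s>0$, then $\|s^\NN\widehat F\|\le\exp\bigl((1+s^4)|X|^2/4\bigr)$.
\end{lemma}

\begin{proof}
By continuity, assume that $B=I-XJ$ is invertible.
The vector $u=e^{Q_X(\phi)}1$ satisfies $a_iu=\sum_jX_{ij}\phi_ju$.
Hence $u=u_0e^{Q_Y}$ with $Y=B^{-1}X$, and $u_0^2=\det(J+X)=\det B$.
The normal form of a skew matrix gives $\|e^{Q_Y}\|^4=\det(I+YY^*)$.
Since $\det P\le e^{\tr(P-I)}$ for $P\ge0$,
\[
 \|s^\NN u\|^4=\det(BB^*+s^4XX^*)\le\exp\bigl(4\operatorname{Re}\av{Q_X}+(1+s^4)|X|^2\bigr).\qedhere
\]
\end{proof}

\section{Quartic integrals}\label{sec:quartic}

Let $g=(g_{ijkl})$ be an alternating complex tensor, and put
\[
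 V=V_g=\frac1{12}\sum g_{ijkl}\,\wick{\eta_i\eta_j\eta_k\eta_l},\qquad \eps=\|g\|_{1|3}.
\]
We call $g$ \emph{traceless} if $\sum_{k,l}g_{ijkl}J_{kl}=0$.
In that case the Wick ordering can be omitted.

For $0\le p\le4$, let $D_{2p-4}$ be the operator obtained from $\sum g_{ijkl}\eta_i\eta_j\eta_k\eta_l$ by substituting $a^*$ for the first $p$ factors and $b$ for the others.
Thus $D_j$ changes the degree by $j$, and
\[
 12\,V(\phi)=D_4+4D_2+6D_0+4D_{-2}+D_{-4}.
\]

\subsection{Operator bounds}

For an operator that changes the degree by $j$, let $\|\cdot\|_m$ be the norm of its block between $\mathcal F_m$ and $\mathcal F_{m+|j|}$.

\begin{lemma}\label{lem:operators}
Put $\bar m=m+4$. Then
\begin{equation}\label{eq:Dsharp}
\begin{gathered}
 \|D_0\|_m\le\|g\|_{2|2}\,m+C\eps m^{3/2},\qquad
 \|D_{\pm2}\|_m\le C\eps\bar m^{3/2},\\
 \|D_{\pm4}\|_m\le C\bigl(|g|\bar m^{1/2}+\|g\|_{2|2}\,\bar m+\eps\bar m^{3/2}\bigr).
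\end{gathered}
\end{equation}
Moreover, if $\|g\|_{2|2}\le\tau$ and $\eps\le\tau$, then for every $j$,
\begin{equation}\label{eq:Dlinear}
 \|D_j\|_m\le C\bigl(\tau\bar m+|g|\bar m^{1/2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For any tensor $w$, put
\[
 T_i=\sum_{j,k,l}w_{ijkl}a_j^*a_la_k,\qquad
 L(w)=\sum_ia_i^*T_i,\qquad
 S(w)=\sum_i(T_i^*T_i+T_iT_i^*).
\]
Antisymmetrizing $w$ in $k,l$ does not change these operators and does not increase $\|w\|_{12|34}$, $\|w\|_{2|2}$ or $\|w\|_{1|3}$.
After this antisymmetrization, the anticommutation relations give, as in \cite{Christiansen},
\begin{equation}\label{eq:anti}
 S(w)=L(w^*w)-4L(u)+2\sum_{j,j'}H_{jj'}a_j^*a_{j'},
\end{equation}
where $u_{jl'j'l}=\sum_{i,k}w_{ijkl}\overline{w_{ij'kl'}}$ and $H_{jj'}=\sum_{i,k,l}w_{ijkl}\overline{w_{ij'kl}}$.
The terms of order six cancel because $T_i$ is odd.
Both $\|u\|_{12|34}$ and $\|H\|$ are at most $\|w\|_{1|3}^2$.
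By Cauchy--Schwarz,
\[
 \|L(w)\|_m\le m^2\|w\|_{12|34},\qquad \|L(w)\|_m^2\le m\|S(w)\|_m .
\]

Let $x$ be the supremum of $\|L(w)\|_m$ over the tensors with $\|w\|_{12|34}\le1$ and $\|w\|_{1|3}\le e$.
By \eqref{eq:contract}, this class is stable under $w\mapsto w^*w$.
So $x^2\le m(x+6e^2m^2)$, and $x\le m+3em^{3/2}$.
By homogeneity and \eqref{eq:anti}, the bounds $\|w\|_{12|34}\le\beta$ and $\|w\|_{1|3}\le e$ imply
\begin{equation}\label{eq:LS1}
 \|L(w)\|_m\le\beta m+3em^{3/2},\qquad \|S(w)\|_m\le C(\beta^2m+e^2m^2).
\end{equation}
Likewise, the class $\|w\|_{2|2},\|w\|_{1|3}\le1$ contains $w^*w$ and $u$ whenever it contains $w$.
Its supremum satisfies $x^2\le m(5x+2m)$.
Hence $\|w\|_{2|2},\|w\|_{1|3}\le\tau$ imply
\begin{equation}\label{eq:LS2}
 \|L(w)\|_m\le6\tau m,\qquad \|S(w)\|_m\le32\tau^2m.
\end{equation}
Applying $J$ to an index preserves all these norms, so both bounds for $D_0$ follow.
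Up to adjoints, it remains to treat $D_4$ and $D_{-2}$.

Write $D_4=\sum_ia_i^*U_i$ with $U_i=\sum g_{ijkl}a_j^*a_k^*a_l^*$.
The terms of order six cancel again, and
\[
 \|D_4\|_m^2\le\bar m\Bigl\|\sum_i(U_i^*U_i+U_iU_i^*)\Bigr\|_m
 \le C\bar m\bigl(|g|^2+\eps^2m+\|L(gg^*)\|_m\bigr).
\]
Now apply \eqref{eq:LS1} or \eqref{eq:LS2} to $gg^*$.

Finally, $D_{-2}=\sum_iT_ia_i$ for a tensor $w$ with the same norms as $g$.
For any $w$, this sum has norm at most $(\bar m\|S(w)\|_m)^{1/2}$.
This proves \eqref{eq:Dlinear}.

For the remaining bound in \eqref{eq:Dsharp}, put $\beta=\eps\bar m^{1/2}$, which we may assume positive.
Let $\Pi$ be the spectral projection of $w^*w$ for $(\beta^2,\infty)$.
The tensor $w(I-\Pi)$ arises from $w$ by a projection on either side, so its $1|3$ norm is at most $\eps$.
By \eqref{eq:LS1}, it contributes at most $C\eps\bar m^{3/2}$.

Write $w\Pi=\sum_aG_a\otimes\overline{X_a}$, with $(X_a)$ an orthonormal basis of the range of $\Pi$.
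Its contribution is $\sum_a\Gamma_aB_a$, where
\[
 \Gamma_a=\sum(G_a)_{ij}a_j^*a_i,\qquad B_a=\sum\overline{(X_a)_{kl}}\,a_la_k .
\]
On $\mathcal F_m$, each $\Gamma_a$ is a sum of $m$ operators acting on one tensor factor.
Hence $\|\sum\Gamma_a\Gamma_a^*\|_m\le m^2\eps^2$.
Also $\sum B_a^*B_a=L(\Pi)$.
The projection $\Pi$ is Hermitian and equals $w'w$ with $\|w'\|_{12|34}\le1/\beta$, so $\|\Pi\|_{1|3}\le\eps/\beta$.
Thus $\|L(\Pi)\|_{m+2}\le4\bar m$ by \eqref{eq:LS1}, and \eqref{eq:CS} completes the proof.
\end{proof}

\subsection{An upper bound independent of the dimension}

\begin{lemma}\label{lem:upper}
Let $0<\gamma\le\frac12$ and $G\ge1+|g|$.
Suppose that $g$ is traceless, $\|g\|_{2|2}\le1-\gamma$ and $\eps\le c\gamma$.
Put $s=(\gamma/10)^{1/4}$.
For $y\in\R$ and $F=\exp(y\,\wick{Q_J}+V)$,
\[
 \|(s/2)^\NN\widehat F\|\le\exp\bigl((1+\gamma)Ny^2/2+CG^2/\gamma^2\bigr).
\]
\end{lemma}

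\begin{proof}
Put $\sigma=s^4$ and $\tau=c_1\gamma$, where the absolute constant $c_1$ is chosen below.
We may assume that $\eps\le\tau$.
We separate the singular values of $g$ above $\tau$ from the others.

As a matrix, $g$ is complex symmetric.
Its Takagi decomposition is $g=\sum_a\lambda_aX_a\otimes X_a$, with $0<\lambda_a\le1-\gamma$ and orthonormal skew matrices $X_a$.
These are orthogonal to $J$, because $g$ is traceless.
Moreover $\|\sum\lambda_a^2X_aX_a^*\|=\eps^2$.
Writing $\sum'$ for the sum over $\lambda_a>\tau$, we get
\begin{equation}\label{eq:large}
 {\sum}'\lambda_a\le|g|^2/\tau,\qquad
 \Bigl\|{\sum}'\lambda_aX_aX_a^*\Bigr\|=\Bigl\|{\sum}'\lambda_aX_a^*X_a\Bigr\|\le\eps^2/\tau\le\tau .
\end{equation}
Put $h=\sum'\lambda_aX_a\otimes X_a$.
The tensors $g'_{ijkl}=h_{ijkl}+h_{iklj}+h_{iljk}$ and $g''=g-g'$ are alternating.
We have $\|g-h\|_{12|34}\le\tau$.
By \eqref{eq:CS} and \eqref{eq:large}, $\|h\|_{13|24}$ and $\|h\|_{14|23}$ are also at most $\tau$.
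Therefore
\begin{equation}\label{eq:small}
 \|g''\|_{2|2}\le3\tau,\qquad \|g''\|_{1|3}\le4\tau,\qquad |g''|\le4|g|.
\end{equation}

Wick's theorem gives
\[
 V_{g'}={\sum}'\lambda_a\wick{Q_{X_a}^2}={\sum}'\lambda_aQ_{X_a}^2-\wick{Q_{X_0}}-e_0,
 \qquad X_0=2{\sum}'\lambda_aX_aJX_a,
\]
with a constant $|e_0|\le\frac12\sum'\lambda_a$.
Regard $X_0/2$ as the product of the block row $(\sqrt{\lambda_a}X_a)$ and the block column $(\sqrt{\lambda_a}JX_a)$.
Then \eqref{eq:large} gives $|X_0|\le2|g|$.

Let $\xi_a$ be independent standard real Gaussian variables.
Then
\[
 F':=\exp(y\,\wick{Q_J}+V_{g'})=e^{-e_0}\,\E\exp(\wick{Q_X}),\qquad
 X=yJ+{\sum}'\sqrt{2\lambda_a}\,\xi_aX_a-X_0 .
\]
Here
\[
 |X|^2\le2(1+\sigma)\Bigl(Ny^2+{\sum}'\lambda_a\xi_a^2\Bigr)+(1+\sigma^{-1})|X_0|^2 .
\]
Since $(1+\sigma)^2\lambda_a\le1-\gamma/2$, we have $\E\exp((1+\sigma)^2\lambda_a\xi_a^2/2)\le\exp(C\lambda_a/\gamma)$.
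Lemma~\ref{lem:gauss} and \eqref{eq:large} now give
\[
 \|s^\NN\widehat{F'}\|\le\exp\bigl((1+\gamma)Ny^2/2+CG^2/\gamma^2\bigr).
\]

To restore $g''$, put $s_t=2^{-t}s$ and $u_t=s_t^\NN e^{tV_{g''}(\phi)}\widehat{F'}$ for $0\le t\le1$.
Then
\[
 \dot u_t=\bigl(-(\log2)\NN+s_t^\NN V_{g''}(\phi)s_t^{-\NN}\bigr)u_t .
\]
Conjugation multiplies a term of degree $j$ by $s_t^j\le16/\sigma$.
By \eqref{eq:Dlinear} and \eqref{eq:small},
\[
 \operatorname{Re}(u_t,\dot u_t)\le\sum_m\Bigl(-m\log2+\frac C\sigma\bigl(\tau(m+4)+|g|\sqrt{m+4}\bigr)\Bigr)\|u_{t,m}\|^2,
\]
where this $C$ does not depend on $c_1$.
For small $c_1$, the right side is at most $CG^2\gamma^{-2}\|u_t\|^2$.
Since $u_1=(s/2)^\NN\widehat F$, the lemma follows.
\end{proof}

\subsection{Nonvanishing}

Put $\Psi=e^{V(\phi)}1=\sum_m\Psi_m$, so that $\Psi_0=\av{e^V}$.
Since $a_i\phi_j+\phi_ja_i=\delta_{ij}$ and $a_i1=0$,
\[
 a_i\Psi=\frac13\sum_{j,k,l}g_{ijkl}\,\wick{\eta_j\eta_k\eta_l}(\phi)\,\Psi .
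\]
Applying $a_i^*$ and summing over $i$ gives the Schwinger--Dyson equations
\begin{equation}\label{eq:SD}
 (m-D_0)\Psi_m=\tfrac13D_4\Psi_{m-4}+D_2\Psi_{m-2}+\tfrac13D_{-2}\Psi_{m+2}.
\end{equation}
Only the last term prevents this system from being triangular.
It is small for $m$ in a long range, and Lemma~\ref{lem:upper} controls the end of that range.

\begin{proposition}\label{prop:nonzero}
Let $0<\gamma\le\frac12$ and $G\ge1+|g|$.
Suppose that $g$ is traceless, $\|g\|_{2|2}\le1-\gamma$ and $\eps G\le c\gamma^{5/2}$.
Then
\[
 |\av{e^V}|\ge\exp(-CG^2/\gamma^2),\qquad
 \|\Psi_m\|\le C(G,\gamma)\,|\av{e^V}|\quad\text{for }m\le G.
\]
\end{proposition}

\begin{proof}
We choose large absolute constants $C_1$ and $C_2$, in this order, and then $c$.
Let $m_1$ be an even integer between $C_2G^2/\gamma^2$ and twice that number.
Then $\eps\sqrt{m_1}\,\gamma^{-3/2}$ is as small as we wish.
For even $m$ with $2\le m\le m_1$, put
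\[
 R_m=C_1\gamma^{-1/2}(m_1/m)^{1/4},\qquad x_m=\frac{\|\Psi_m\|}{R_2R_4\cdots R_m}.
\]
Put also $x_0=|\Psi_0|$ and $x_{-2}=0$.
The odd components of $\Psi$ vanish.

Let $2\le m<m_1$.
By \eqref{eq:Dsharp}, $\|D_0\|_m\le(1-\gamma/2)m$.
Hence \eqref{eq:SD} and \eqref{eq:Dsharp} give
\[
 \|\Psi_m\|\le\frac C\gamma\Bigl(\sqrt{m_1/m}\,\|\Psi_{m-4}\|+\eps\sqrt m\,\bigl(\|\Psi_{m-2}\|+\|\Psi_{m+2}\|\bigr)\Bigr).
\]
The $R_m$ decrease and are at least $1$.
Therefore
\[
 x_m\le CC_1^{-2}x_{m-4}+CC_1\eps\sqrt{m_1}\,\gamma^{-3/2}(x_{m-2}+x_{m+2})
 \le\tfrac12\max(x_{m-4},x_{m-2},x_{m+2}).
\]
So the maximum of $x_m$ is attained at $m=0$ or $m=m_1$.
Lemma~\ref{lem:upper} with $y=0$ gives
\[
 x_{m_1}\le e^{CG^2/\gamma^2}\bigl(4\sqrt{10}/C_1\bigr)^{m_1/2}\le e^{-m_1}.
\]
We conclude that
\begin{equation}\label{eq:max}
 x_m\le\max(|\Psi_0|,e^{-m_1})\qquad(m\le m_1).
\end{equation}

For $0\le z\le1$, the tensor $zg$ satisfies the same hypotheses.
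Put $Z(z)=\av{e^{zV}}$.
We have $R_2R_4\le C_1^2\sqrt{m_1}/\gamma$.
By \eqref{eq:pairing} and the case $m=4$ of \eqref{eq:max},
\[
 |Z'(z)|=|\av{Ve^{zV}}|\le CC_1^2\frac{G\sqrt{m_1}}\gamma\max(|Z(z)|,e^{-m_1})
 \le\frac{m_1}2\max(|Z(z)|,e^{-m_1}).
\]
Since $Z(0)=1$, we have $|Z(z)|\ge e^{-m_1z/2}$ as long as $|Z|\ge e^{-m_1}$.
Thus this bound holds on all of $[0,1]$.
The first assertion follows, and then \eqref{eq:max} gives the second.
\end{proof}

\subsection{A radial integral}

The constant curvature part of a curvature tensor will produce an integral over a real parameter $\rho$.
Put $I_\rho(F)=\int Fe^{\rho Q_J+V}$.
Rescaling the generators gives, for $F$ homogeneous of degree $l$ and $\rho>0$,
\begin{equation}\label{eq:rescale}
 I_\rho(F)=\rho^{N-l/2}\av{Fe^{V/\rho^2}}.
\end{equation}

\begin{proposition}\label{prop:radial}
Let $0<\gamma\le\frac14$ and $G\ge1+|g|$.
Suppose that $g$ is traceless, that every $\av{V^j}$ is real, and that
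\begin{equation}\label{eq:hyp}
 \|g\|_{2|2}\le1-2\gamma,\qquad \eps G\le c\gamma^{5/2},\qquad G\le c\gamma^2\sqrt N.
\end{equation}
Put $\rho_0=\sqrt{1-\gamma}$.
\begin{enumerate}
\item If $\rho\ge\rho_0$, then $\av{e^{V/\rho^2}}\ge\exp(-CG^2/\gamma^2)$.
\item If $0\le\rho\le\rho_0$ and $F$ is homogeneous of degree $l$, then
\[
 e^{-N\rho^2/2}|I_\rho(F)|\le(C/\gamma)^l\|\widehat F\|\exp\bigl(-N/2-\gamma^2N/4+CG^2/\gamma^2\bigr).
\]
\item For every $p\ge0$, we have $\int_0^\infty\rho^pe^{-N\rho^2/2}I_\rho(1)\,d\rho>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\le z\le\rho_0^{-2}$, we have $\|zg\|_{2|2}\le1-\gamma$.
Proposition~\ref{prop:nonzero} applies to $zg$, with $2G$ in place of $G$.
Since $\av{e^{zV}}$ is real and equals $1$ at $z=0$, this proves (1).

For (2), put $y=\rho/\rho_0-1\in[-1,0]$.
Then
\[
 I_\rho(F)=\rho_0^{N-l/2}e^{Ny}\bigl\langle F\exp(y\,\wick{Q_J}+V/\rho_0^2)\bigr\rangle .
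\]
Apply \eqref{eq:pairing} and Lemma~\ref{lem:upper}.
The claim follows from $\log\rho_0\le-\gamma/2-\gamma^2/4$ and
\[
 y+\frac{1+\gamma}2y^2-\frac{\rho^2}2=-\frac12+\frac\gamma2\bigl(y^2+(1+y)^2\bigr)\le-\frac{1-\gamma}2 .
\]

In (3), the integrand is positive for $\rho\ge\rho_0$.
By (1) and \eqref{eq:rescale}, the interval $[1,1+1/N]$ contributes at least $N^{-1}\exp(-N/2-2-CG^2/\gamma^2)$.
The last condition in \eqref{eq:hyp} gives $G^2/\gamma^2\le c^2\gamma^2N$ and $\sqrt N\le c\gamma^2N$.
So this contribution exceeds the bound that (2) gives on $[0,\rho_0]$.
\end{proof}

\section{Positivity of Schur forms}\label{sec:A}

In this section and the next, $M$ is a $\delta$-pinched $k\times k$ matrix on $\C^n$ with $\|M\|\le\Lambda$.
We put $d=n-k\ge0$ and $N=k+n$.
Note that $\Lambda\ge\delta$.

\subsection{Scaling and the spectral gap}

For Hermitian matrices $X$ and $Y$, put $f(X,Y)=\sum A_{a\bar b\mu\bar\nu}X_{ab}Y_{\mu\nu}$.
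We may apply a congruence to $M$, multiply it by a positive number, and change coordinates in $\C^n$.
These operations affect neither the weak positivity nor the Lefschetz property of $\det M$.

\begin{lemma}\label{lem:scaling}
After such operations, $f(X,Y)=\tr X\tr Y+v(X,Y)$, where $v(I,\cdot)=v(\cdot,I)=0$ and the tensor $v=(v_{a\bar b\mu\bar\nu})$ satisfies
\[
 \|v\|_{12|34}\le(1-\delta^3)\sqrt{kn},\qquad
 \|v\|_{13|24},\ \|v\|_{14|23}\le\Lambda':=2\delta^{-3}\Lambda .
\]
\end{lemma}

\begin{proof}
Let $P\ge0$ have trace $k$.
The matrix representing $f(P,\cdot)$ has its eigenvalues in $[\delta k,k]$.
Let $P'$ be the multiple of its inverse that has trace $n$.
In the same way, $f(\cdot,P')$ defines a new positive matrix of trace $k$.
By Brouwer's theorem we may assume that this matrix is $P$.
The eigenvalues of $P$ and $P'$ then lie in $[\delta,1/\delta]$.

Replace $f(X,Y)$ by $f(P^{1/2}XP^{1/2},P'^{1/2}YP'^{1/2})$ divided by $f(P,P')/(kn)$.
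This last number lies in $[\delta,1]$.
Now $f(I,Y)=k\tr Y$, $f(X,I)=n\tr X$ and $\|M\|\le\delta^{-3}\Lambda$.
This gives all the assertions except the bound on $\|v\|_{12|34}$.

The form $f_1(X,Y)=f(X,Y)-\delta^3\tr X\tr Y$ is nonnegative for $X,Y\ge0$.
It agrees with $v$ on traceless matrices.
Take spectral decompositions $X=\sum x_iP_i$ and $Y=\sum y_jP_j'$ into projections of rank one.
The nonnegative matrix $(f_1(P_i,P'_j))$ has row sums $(1-\delta^3)n$ and column sums $(1-\delta^3)k$.
By Cauchy--Schwarz, $|f_1(X,Y)|\le(1-\delta^3)\sqrt{kn}\,|X|\,|Y|$.
\end{proof}

From now on $M$ is normalized in this way, and $\omega$ is the standard form in the new coordinates.

\subsection{The determinant as a quartic integral}

Take as generators of $\mathcal F$ auxiliary pairs $\theta_a,\bar\theta_a$ for $a\le k$, together with the pairs $\psi_\mu=dz_\mu$ and $\bar\psi_\mu=\frac{\ii}2d\bar z_\mu$.
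Then $Q_J=\vartheta+\omega$, where $\vartheta=\sum\theta_a\bar\theta_a$.
Put
\[
 V=\frac2N\sum v_{a\bar b\mu\bar\nu}\,\theta_a\bar\theta_b\psi_\mu\bar\psi_\nu .
\]
The corresponding alternating tensor $g$ has the entry $v_{a\bar b\mu\bar\nu}/N$ at $(\theta_a,\bar\theta_b,\psi_\mu,\bar\psi_\nu)$.
It is traceless by Lemma~\ref{lem:scaling}.

Each pair of generators occurs in two orders, so $\|g\|_{2|2}=2\|v\|_{2|2}/N$.
Also $\|v\|_{1|3}\le\sqrt N\Lambda'$ and $|v|\le N\Lambda'$.
Hence
\begin{equation}\label{eq:gnorms}
 \|g\|_{2|2}\le\max(1-\delta^3,\,2\Lambda'/N),\qquad \eps\le C\Lambda'/\sqrt N,\qquad |g|\le C\Lambda'.
\end{equation}
The antilinear map that reverses products and exchanges barred and unbarred generators fixes $V$, $Q_J$ and the top monomial.
So every $\av{V^j}$ is real.

\begin{lemma}\label{lem:integral}
There is a constant $C_{k,n}>0$ such that, for every form $F$ on $\C^n$ of degree $2j\le2d$,
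\[
 \frac{F\wedge\omega^{d-j}\wedge\det M}{\omega^n/n!}
 =C_{k,n}\Bigl(\frac2N\Bigr)^j\int_0^\infty\rho^{d-j+1}e^{-N\rho^2/2}I_\rho(F)\,d\rho .
\]
\end{lemma}

\begin{proof}
The form $\det M$ is the coefficient of $\prod_a\theta_a\bar\theta_a$ in $\exp(\sum\alpha_{ab}\theta_a\bar\theta_b)$.
So the left side is $\int F\omega^{d-j}\exp(\vartheta\omega+NV/2)$.
For $q=p+d-j$,
\[
 \omega^{d-j}\frac{(\vartheta\omega)^p}{p!}
 =2\int_0^\infty t^{d-j+1}e^{-t^2}\,\frac{(t\vartheta)^p}{p!}\frac{(t\omega)^q}{q!}\,dt .
\]
For degree reasons, $\int F\vartheta^p\omega^qe^{NV/2}=0$ when $q\ne p+d-j$.
The left side therefore equals
\[
 2\int_0^\infty t^{d-j+1}e^{-t^2}\Bigl(\int Fe^{tQ_J+NV/2}\Bigr)dt .
\]
Substitute $t=\rho\sqrt{N/2}$ and multiply each generator by $(2/N)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Restrict to a $k$-plane and apply Lemma~\ref{lem:schur}.
It then suffices to prove that $\det M>0$ when $r=n=k$ and $\Lambda\le c\delta^7k^{1/4}$.

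Take $\gamma=\delta^3/4$ and $G=C\Lambda'$.
Since $\Lambda\ge\delta$, we have $k^{1/4}\ge\delta^{-6}/c$.
By \eqref{eq:gnorms},
\[
 \|g\|_{2|2}\le1-2\gamma,\qquad \eps G\le Cc^2\delta^8,\qquad G\le Cc\,\delta^4k^{1/4}\le Cc^2\delta^{10}\sqrt k .
\]
Thus \eqref{eq:hyp} holds for small $c$.
Lemma~\ref{lem:integral} with $F=1$ and Proposition~\ref{prop:radial}(3) give $\det M>0$.

For the last assertion of the theorem, normalize $\|M\|=1$.
Then $M$ is $\kappa(M)^{-1}$-pinched.
\end{proof}

\section{The Lefschetz and Hodge--Riemann properties}\label{sec:B}

We fix $\delta$, $\Lambda$ and $d$, and let $k\to\infty$.
Constants in this section may depend on these three numbers, and $o(1)$ is uniform in everything else.
Take $\gamma=\delta^3/4$ and a constant $G\ge\max(1+|g|,2d+2)$.
By \eqref{eq:gnorms}, $\eps=o(1)$ and \eqref{eq:hyp} holds for large $k$.

\subsection{Correlations of bounded degree}

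Fix $\rho\ge\rho_0$.
In this subsection, $\Psi$ and $D_j$ refer to $V/\rho^2$, and $Z=\Psi_0>0$.
The singular value decomposition of the real bilinear form $v$ gives
\[
 V/\rho^2=\sum_a\lambda_ax_ay_a,\qquad
 x_a=\sum(A_a)_{pq}\theta_p\bar\theta_q,\qquad y_a=\sum(B_a)_{\mu\nu}\psi_\mu\bar\psi_\nu .
\]
Here $(A_a)$ and $(B_a)$ are orthonormal families of traceless Hermitian matrices, and
\begin{equation}\label{eq:svd}
 0\le\lambda_a\le1-\gamma,\qquad \sum\lambda_a^2\le C,\qquad
 \Bigl\|\sum\lambda_a^2A_a^2\Bigr\|+\Bigl\|\sum\lambda_a^2B_a^2\Bigr\|\le C\eps^2 .
\end{equation}

\begin{lemma}\label{lem:limit}
For $m\le2d$, we have $\|\Psi_m/Z-(e^T)_m\|=o(1)$, where
\[
 T=\sum_a\frac{\lambda_ax_ay_a-\frac12\lambda_a^2(x_a^2+y_a^2)}{1-\lambda_a^2}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:nonzero}, $\Psi_m/Z$ is bounded for $m\le2d+2$.
The operator $\frac13D_4$ is multiplication by $4V/\rho^2$.
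So \eqref{eq:SD} and \eqref{eq:Dsharp} show that $u_m=\Psi_m/Z$ satisfies
\begin{equation}\label{eq:triangular}
 u_0=1,\qquad (m-D_0)u_m=4\rho^{-2}Vu_{m-4}+o(1)\quad(0<m\le2d).
\end{equation}
In these degrees $D_4$ and $(m-D_0)^{-1}$ are bounded.
By induction, it suffices to show that $u_m=(e^T)_m$ also satisfies \eqref{eq:triangular}.

Since $\av{x_ax_b}=\av{y_ay_b}=-\delta_{ab}$, we have $D_0x_a=-2\lambda_ay_a$ and $D_0y_a=-2\lambda_ax_a$.
Let $T'$ be obtained from $T$ by applying these two rules as a derivation.
A direct computation gives $4T-T'=4V/\rho^2$.
In $D_0(T^j)$, the terms in which both annihilation operators act on the same quadratic factor sum to $jT^{j-1}T'$.
It remains to show that the other terms are $o(1)$.

Let $t$ be the coefficient tensor of $T$, with the pairs of indices $12$ and $34$ corresponding to the two quadratic factors.
By \eqref{eq:svd}, $|t|\le C$ and $\|t\|_{1|3}\le C\eps$.
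The norms $\|t\|_{13|24}$ and $\|t\|_{14|23}$ are also $o(1)$.
For the part $\sum\lambda_ax_ay_a$ this follows from Lemma~\ref{lem:scaling}.
The rest of $T$ has coefficients $O(\lambda_a^2)$, so \eqref{eq:CS} and \eqref{eq:svd} apply to it.

Each remaining term of $D_0(T^j)$ is a contraction of $g$ with $t^{\otimes j}$ along two indices from different pairs.
Its norm is at most $C|g|$ times the operator norm of $t^{\otimes j}$ for the splitting that isolates those two indices.
If they lie in different copies of $t$, that norm is $O(\|t\|_{1|3}^2)$.
Otherwise it is $O(\|t\|_{13|24}+\|t\|_{14|23})$.
\end{proof}

Primitive forms on $\C^n$ are those annihilated by contraction with $\omega$.
Hence $\widehat\zeta=\zeta$ for every sum $\zeta$ of primitive forms.
Since $\omega^\sharp=-\omega$, the map $\sharp$ preserves primitivity.

\begin{lemma}\label{lem:coercive}
For large $k$, every sum $\zeta$ of primitive forms of degrees at most $d$ satisfies
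\[
 \operatorname{Re}\av{\zeta\zeta^\sharp e^{V/\rho^2}}\ge cZ\|\zeta\|^2 .
\]
\end{lemma}

\begin{proof}
Assume that $\|\zeta\|=1$ and put $F=\zeta\zeta^\sharp$.
By Wick's theorem, $\widehat F$ has bounded norm and degree at most $2d$, and it involves only $\psi$ and $\bar\psi$.

Put $\sigma_a^2=\lambda_a^2/(1-\lambda_a^2)$.
The part of $e^T$ that is free of $\theta$ and $\bar\theta$ is
\[
 \exp\Bigl(-\frac12\sum\sigma_a^2y_a^2\Bigr)=\E\,e^Q,\qquad
 Q=\ii\sum B_{\mu\nu}\psi_\mu\bar\psi_\nu,\qquad B=\sum\sigma_a\xi_aB_a,
\]
where the $\xi_a$ are independent standard real Gaussian variables.
Since $y_a^\sharp=-y_a$, we have $Q^\sharp=Q$.
Let $D$ be the adjoint of multiplication by $Q$.
It commutes with $\sharp$.
By \eqref{eq:pairing} and Lemma~\ref{lem:limit},
\[
 \av{Fe^{V/\rho^2}}/Z=\E\,(1,e^D\widehat F)+o(1).
\]

We have $\phi_i':=e^D\phi_ie^{-D}=a_i^*+\sum_jJ'_{ij}a_j$, where $J'$ is skew and $\|J'-J\|=\|B\|$.
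Thus $e^D\widehat F=\zeta(\phi')\zeta^\sharp(\phi')1$.
Put $u=e^D\zeta$.
Then $\zeta(\phi')1=u$ and $\zeta^\sharp(\phi')1=u^\sharp$.
By Wick's theorem, $(1,e^D\widehat F)$ is the complete contraction of $u$ with $u^\sharp$ by means of $J'$.
With $J$ in place of $J'$, this contraction would be $\|u\|^2$.
Hence
\[
 (1,e^D\widehat F)=\|u\|^2\bigl(1+O(\|B\|(1+\|B\|)^d)\bigr).
\]

In degrees at most $d$, the operators $e^{\pm D}$ have norm at most $C(1+|B|)^d$.
This bounds both $\|u\|$ and $\|u\|^{-1}$.
By \eqref{eq:svd}, each moment of $|B|$ is bounded, so $\E\|u\|^2\ge c$.
Finally,
\[
 \E\|B\|^4\le\E\tr B^4\le3\tr\Bigl(\sum\sigma_a^2B_a^2\Bigr)^2\le C\eps^2 .
\]
By H\"older's inequality, the error term has mean $o(1)$.
\end{proof}

\subsection{The Lefschetz isomorphism and proof of Theorem~\ref{thm:B}}

\begin{proposition}\label{prop:HL}
For $k\ge k_0(\delta,\Lambda,d)$, the map $\alpha\mapsto\alpha\wedge\det M$ is injective on forms of degree $d$.
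\end{proposition}

\begin{proof}
Let $\alpha=\sum_i\omega^i\wedge\alpha_{d-2i}$ be the Lefschetz decomposition of a nonzero form.
Put $\beta=\sum_i\omega^i\wedge\alpha_{d-2i}^\sharp$ and $\zeta_l=(2/N)^{l/2}\alpha_l$.
Normalize $\sum\|\zeta_l\|^2=1$.
By Lemma~\ref{lem:integral}, the coefficient of $\alpha\wedge\beta\wedge\det M$ is a positive multiple of
\[
 \int_0^\infty\rho^{d+1}e^{-N\rho^2/2}\sum_{l,l'}\rho^{-(l+l')/2}I_\rho(\zeta_l\zeta_{l'}^\sharp)\,d\rho .
\]
By \eqref{eq:rescale}, the inner sum equals $\rho^N\av{\zeta\zeta^\sharp e^{V/\rho^2}}$ with $\zeta=\sum_l\rho^{-l}\zeta_l$.
By Lemma~\ref{lem:coercive} and Proposition~\ref{prop:radial}(1), its real part is positive for $\rho\ge\rho_0$.
The interval $[1,1+1/N]$ contributes at least $cN^{-1}e^{-N/2}$ to the real part of the integral.
By Proposition~\ref{prop:radial}(2), the interval $[0,\rho_0]$ contributes $O(e^{-N/2-\gamma^2N/4})$.
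So $\alpha\wedge\beta\wedge\det M\ne0$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We return to the original coordinates and the original $\omega$, and normalize $\|M\|=1$.
Put $M_t=(1-t)M+t\omega I_k$ for $0\le t\le1$.
For $2j\le d$,
\[
 \det M_t\wedge\omega^{2j}=\det(M_t\oplus\omega I_{2j}).
\]
The matrix on the right is $\kappa^{-1}$-pinched and has norm at most $1$.
Apply Proposition~\ref{prop:HL} to it, with $d-2j$ in place of $d$.
For large $k$, the path $\det M_t$ then satisfies Definition~\ref{def:HR} in every bidegree.
\end{proof}

\section{The Gauss--Bonnet integrand}\label{sec:C}

Our convention is $R_{ijij}=K(e_i,e_j)$.
Let $R^0$ be the curvature tensor of the unit sphere.
Put $R(X,Y)=\sum R_{ijkl}X_{ik}Y_{jl}$, so that $R^0(X,Y)=\tr X\tr Y-\tr XY$.
For complex vectors $x$ and $y$, the number $R(xx^*,yy^*)$ is the unnormalized complex sectional curvature.

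We use the following fact \cite{Hernandez,YZ}: if all sectional curvatures lie in an interval $[a,4a]$ with $a\ge0$, then all complex sectional curvatures are nonnegative.

\begin{lemma}\label{lem:real}
Let $\delta\le K\le1$ and $n\ge4/\delta$.
After a linear change of coordinates and multiplication by a positive number, $R$ becomes $R^0+W$, where $W$ has zero Ricci tensor and
\[
 \|W\|_{1|3}\le C\delta^{-3}s(R),\qquad
 \|W\|_{13|24}\le\max\bigl((1-\delta^3/4)n,\ 8\delta^{-3}\|\mathcal R\|+1\bigr).
\]
If $\delta>1/4$, then also $\|W\|_{13|24}\le\bigl(1-\delta^2(4\delta-1)/12\bigr)n$.
In all cases $\|W\|_{12|34}\le2\|W\|_{13|24}$.
\end{lemma}

\begin{proof}
Consider the real symmetric matrices $P$ of trace $n$ with eigenvalues in $[\delta/2,2/\delta]$.
For such $P$, the matrix representing $R(P,\cdot)$ has its eigenvalues in $[\delta n/2,n]$.
Its inverse, normalized to have trace $n$, lies in the same set.
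Let $P$ be a fixed point of this map.

Pull $R$ back by $P^{1/2}$ and divide by $R(P,P)/(n^2-n)\in[\delta/2,1]$.
The resulting tensor $\widetilde R$ has Ricci tensor $(n-1)I$.
Its operator norms are at most $8\delta^{-3}$ times those of $R$.
Put $W=\widetilde R-R^0$.
Since $s(R)=\|R\|_{1|3}\ge\delta\sqrt{n-1}$, the first bound follows.

For $\delta'=\delta^3/4$, the tensor $R_1=\widetilde R-\delta'R^0$ has nonnegative sectional curvature.
Its Ricci tensor is $(1-\delta')(n-1)I$.
As in Lemma~\ref{lem:scaling}, this gives $|R_1(X,Y)|\le(1-\delta')(n-1)|X||Y|$ for real symmetric $X$ and $Y$.
We have $W(I,\cdot)=0$, and $W(X,Y)=R_1(X,Y)+(1-\delta')\tr XY$ for traceless $X$ and $Y$.
Therefore
\begin{equation}\label{eq:realgap}
 |W(X,Y)|\le(1-\delta')\,n\,|X|\,|Y|
\end{equation}
on symmetric matrices.

Symmetric and skew matrices are orthogonal for $W(\cdot,\cdot)$.
On skew matrices, the Bianchi identity gives $W(X,Y)=\frac12\sum W_{ikjl}X_{ik}Y_{jl}$.
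The norm of this restriction is $\frac12\|W\|_{12|34}$, which is the norm of the curvature operator of $W$.
This proves the second bound and the last assertion.

If $\delta>1/4$, put $\delta_1=(4\delta-1)/3$.
The sectional curvatures of $R-\delta_1R^0$ lie in $[a,4a]$ with $a=(1-\delta)/3$.
So, for $\delta'=\delta_1\delta^2/4$, the tensor $\widetilde R-\delta'R^0$ has nonnegative complex sectional curvature.
The proof of \eqref{eq:realgap} then applies to all Hermitian $X$ and $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $\delta\sqrt{n-1}\le s(R)\le c_\delta n^{3/4}$, we have $n^{1/4}\ge\delta/(2c_\delta)$.
So Lemma~\ref{lem:real} applies when $c_\delta$ is small.
Its operations multiply $\Pf(R)$ by a positive number.

Take $N=n$ and generators $\theta_i,\bar\theta_i$.
Up to a positive factor, the Gauss--Bonnet integrand is
\[
 \Pf(R)=\int\exp\Bigl(\frac14\sum R_{ijkl}\,\theta_i\bar\theta_k\theta_j\bar\theta_l\Bigr).
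\]
The tensor $R^0$ contributes $Q_J^2/2$ to the exponent, and $e^{Q_J^2/2}=\E\,e^{\xi Q_J}$ for a standard real Gaussian variable $\xi$.
Substitute $\xi=\rho\sqrt n$ and rescale the generators.
Then $\Pf(R)$ is a positive multiple of
\[
 \int_{-\infty}^\infty e^{-n\rho^2/2}I_\rho(1)\,d\rho,\qquad
 V=\frac1{4n}\sum W_{ijkl}\,\theta_i\bar\theta_k\theta_j\bar\theta_l .
\]
The integrand is even in $\rho$, because $n$ is even.

The alternating tensor $g$ of $V$ is real and has the entry $-W_{ijkl}/(2n)$ at $(\theta_i,\theta_j,\bar\theta_k,\bar\theta_l)$.
It is traceless, because $W$ has zero Ricci tensor.
By Lemma~\ref{lem:real},
\[
 \|g\|_{2|2}=\max\Bigl(\frac{\|W\|_{12|34}}{2n},\frac{\|W\|_{13|24}}n\Bigr)\le1-2\gamma,
\]
with $\gamma=\delta^3/16$ in case (1) and $\gamma=\delta^2(4\delta-1)/48$ in case (2).

Moreover $\eps\le C\delta^{-3}s(R)/n$ and $|g|\le\eps\sqrt{2n}$.
Take $G=C\delta^{-3}s(R)/\sqrt n$.
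Then
\[
 \eps G\le C\delta^{-6}c_\delta^2,\qquad G\le C\delta^{-3}c_\delta n^{1/4}\le C\delta^{-4}c_\delta^2\sqrt n .
\]
Thus \eqref{eq:hyp} holds for small $c_\delta$, and $c_\delta=c\,\delta^7$ suffices in case (1).
Proposition~\ref{prop:radial}(3) completes the proof.
\end{proof}

\section{Open questions}\label{sec:open}

We do not expect our exponents to be optimal.
For a $k\times k$ matrix on $\C^k$, pinching alone gives $\|M\|\le Ck$, whereas Theorem~\ref{thm:A} requires $\|M\|=O(k^{1/4})$.
We have not been able to close this gap, or the corresponding gap in Theorem~\ref{thm:C}.

\begin{question}
Fix $\delta>0$.
Is $\det M>0$ for every $\delta$-pinched $k\times k$ matrix on $\C^k$, once $k$ is large?
Does $\delta\le K\le1$ imply $\Pf(R)>0$ in all large even dimensions?
\end{question}

Our method gives no information in small degree.
In particular, it does not address the case that follows Wan's theorem on $c_3$.

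\begin{question}
Is $c_4(M)$ strictly weakly positive for every Griffiths positive $4\times4$ matrix $M$?
\end{question}

\end{document}
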